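\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\bv{\mathbf{v}}
\def\bd{\mathbf{d}}
\def\bT{\mathbf{T}}
\def\Op{\mathrm{Op}}
\def\Lip{\mathrm{Lip}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[QUE metrics on surfaces]{Quantum uniquely ergodic metrics on every closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth metric on a closed surface can be approximated, in its conformal class and in $C^{1,\alpha}$ for any $\alpha<1/2$, by metrics whose Laplace eigenfunctions equidistribute in phase space without exception.
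\end{abstract}


\maketitle

\section{Introduction}

If $(M,g)$ is a closed connected Riemannian manifold, each eigenfunction of the Laplacian defines a distribution on phase space, and the high energy limits of these distributions can be compared with the Liouville measure. When the geodesic flow is ergodic, a density one subsequence of any eigenbasis converges to that measure \cite{Sh,Z87,CdV}. The metric is called \emph{quantum uniquely ergodic} (QUE) if \emph{every} sequence of eigenfunctions does so. Rudnick and Sarnak~\cite{RS} conjectured that negatively curved metrics are QUE. Here are some landmarks (see \cite{N} for a recent survey):
\begin{itemize}
\item equidistribution of Hecke eigenfunctions on compact arithmetic surfaces, by Lindenstrauss~\cite{L};
\item positive entropy of the limit measures in negative curvature, by Anantharaman~\cite{A}, and full support on hyperbolic surfaces, by Dyatlov and Jin~\cite{DJ};
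\item equidistribution of random eigenbases of the round sphere, by Zelditch~\cite{Z92} and VanderKam~\cite{V};
\item ergodic billiards that are not QUE, by Hassell~\cite{H}.
\end{itemize}
The equidistribution theorems in this list concern particular eigenbases. The round sphere and the flat tori are not QUE, and we have not found in the literature any QUE metric on either of these two surfaces.

Chatterjee and Galkowski~\cite{CG} showed that the Laplacian of a domain or of a manifold becomes QUE after a small random perturbation. Their perturbation is a nonlocal operator, obtained by rotating blocks of eigenfunctions. They asked whether one can perturb the geometry instead (in their setting, the domain). In very high regularity KAM theory stands in the way, even for density one subsequences; see Gomes~\cite{G}.

In this paper we show that on closed surfaces a $C^1$-small perturbation of the metric always suffices. Nothing is assumed about the topology, the curvature or the geodesic flow.

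The perturbation consists of finitely many small rotationally symmetric lenses. Symmetric caps that meet all geodesics were used by Donnay~\cite{D} and by Donnay and Pugh~\cite{DP} to produce chaotic geodesic flows. Our lenses act on geodesics as twist maps that are only H\"older continuous. The link between the roughness of a shear and its mixing is studied by Galeati and Gubinelli~\cite{GG}, and the description of eigenfunctions as fixed vectors of a product of scattering matrices comes from Doron and Smilansky~\cite{DS}.

Our metrics are not $C^2$, so the result says nothing about the conjecture of Rudnick and Sarnak. The method stops at $C^{1,1/2}$, where the twists are no longer rough enough. We do not know whether QUE metrics are $C^2$-dense on surfaces.

\smallskip

The precise statements are as follows. Let $M$ be a closed connected surface, and fix a semiclassical quantization $\Op_h$ on it (see \cite{Zw}). A $C^1$ metric $g$ is \emph{QUE} if, for every sequence of $L^2$-normalized solutions of $-\Delta_g\psi_n=\lambda_n^2\psi_n$ with $\lambda_n\to\infty$,
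$$
\langle \Op_{1/\lambda_n}(a)\psi_n,\psi_n\rangle\to\int_{S^*_gM}a\,dL
\quad\text{for all } a\in C_c^\infty(T^*M),
$$
where $L$ is the normalized Liouville measure.

\begin{thm}\label{t.main}
Let $g_0$ be a smooth metric on $M$ and let $0<\alpha<1/2$. There are functions $u$ of arbitrarily small $C^{1,\alpha}$ norm such that $e^{2u}g_0$ is QUE.
\end{thm}

\begin{corol}
QUE metrics are dense in the space of $C^1$ metrics on $M$.
\end{corol}

\begin{proof}
Approximate by a smooth metric and apply theorem~\ref{t.main}.
\end{proof}

\section{Some preliminaries}

\subsection{A reduction}

We first make room for the lenses.

\begin{lemma}\label{l.discs}
There are smooth metrics $g_1=e^{2u}g_0$, with $\|u\|_{C^{1,\alpha}}$ arbitrarily small, that admit numbers $\varrho,\Lambda>0$ and finitely many disjoint flat discs $D_j$ of radius $6\varrho$ such that:
\begin{enumerate}
\item a geodesic segment of length $2\Lambda$ has no conjugate points and crosses each disc at most once;
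\item a geodesic segment of length $\Lambda$ contains a chord of some $D_j$ whose distance to the center lies in $(\varrho,2\varrho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\Lambda$, and let $\varrho\ll\Lambda$. Mark the points of a maximal $\varrho/100$-separated set independently with probability $1/2$. Call \emph{centers} the marked points that have no other marked point within distance $15\varrho$.

Along a $g_0$-geodesic of length $\Lambda/2$ there are at least $c/\varrho$ independent chances, each of probability at least $c>0$, to find a center at distance between $1.4\varrho$ and $1.6\varrho$ from it. Take a union bound over a net of $\varrho^{-C}$ geodesics. For small $\varrho$ we get a choice of centers that works for all geodesics, with $1.3$ and $1.7$ in place of $1.4$ and $1.6$.

Near each center write $g_0=e^{2w}|dz|^2$ with $w=O(|z|^2)$. Put $u=-\chi(|z|/\varrho)w$, where $\chi=1$ on $[0,6]$ and $\chi=0$ on $[7,\infty)$. Then $\|u\|_{C^k}\le C\varrho^{2-k}$ for $k\le2$. So $u$ is small in $C^{1,\alpha}$, the curvature of $g_1$ is bounded independently of $\varrho$, and geodesics of length $2\Lambda$ move by at most $C\Lambda^2\varrho$. Both properties follow if $\Lambda$ was small enough.
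\end{proof}

We fix such a $g_1$ and rescale it so that $\varrho=1$. An oriented chord of $D_j$ is described by $(\phi,Y)$, where $\phi\in\T=\R/2\pi\Z$ is its direction and $Y$ is its signed distance to the center. These coordinates are symplectic. Let
$$
I=\{Y;\ 1<|Y|<2\}.
$$

Take a chord $z$ of $D_i$ with $|Y|\le5/2$, and follow its $g_1$-geodesic backwards until it crosses another disc with $Y\in I$. Let $j_0=i,j_1,\dots,j_p$ list the discs that are crossed with $|Y|\le5/2$. If $\cN$ is a small neighborhood of $z$, the geodesics issued from $\cN$ cross these discs with $|Y|<2.9$, and they cross the last one with $Y$ in a compact subset of $I$. They also stay at distance more than $2.1$ from the other centers. We call $j_0,\dots,j_p$ the \emph{itinerary} of $\cN$. We fix finitely many such sets $\cN$ and a subordinate partition of unity on $\{|Y|\le5/2\}$.

On $\cN$ we have one coordinate system $(\phi_q,Y_q)$ for each $q=0,\dots,p$. A level curve of $Y_q$ is obtained by rotating a chord, and the corresponding normal Jacobi field vanishes at the midpoint of that chord. Since there are no conjugate points,
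\begin{equation}\label{e.transv}
dY_q\wedge dY_{q'}\ne0\quad\text{on }\cN,\qquad\text{if } q\ne q'.
\end{equation}

\subsection{Lenses}

Let $1/2<\beta'<1$, and let $F\in C^{1,\beta'}(\R)$ be even and supported in $\bar I$. Define $V$ by Abel's equation
\begin{equation}\label{e.abel}
F(Y)=2\int_{|Y|}^\infty V(\rho)\sqrt{\rho^2-Y^2}\,\frac{d\rho}{\rho}.
\end{equation}
In the variables $Y^2$ and $\rho^2$, the function $V/\rho^2$ is a constant times the right-sided derivative of $F$ of order $3/2$. Hence $V$ vanishes for $\rho\ge2$, and $V/\rho^2$ is an analytic function of $\rho^2$ for $\rho<1$. Moreover $\|V\|_{C^{\alpha'}}\le C\|F\|_{C^{1,\beta'}}$, where $\alpha'=\beta'-1/2$.

If $|V|\le1/2$, the \emph{lens with phase $F$} is the metric $(1+V(\rho))^2d\rho^2+\rho^2d\phi^2$. Define $x$ by $dx=(1+V)\,d\rho/\rho$, with $x=\log\rho$ for $\rho\ge2$. The metric becomes $\rho(x)^2(dx^2+d\phi^2)$. So in the coordinate $e^{x+i\phi}$ the lens is a conformal perturbation of the flat metric, supported in the disc of radius $2$ and smooth near the center. Its $C^{1,\alpha'}$ size tends to zero with $\|F\|_{C^{1,\beta'}}$.

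The \emph{twist} of the lens is the map $\tau(\phi,Y)=(\phi+G(Y),Y)$, where $G=-F'$.

\subsection{Random phases}

Fix $\beta\in(\alpha+1/2,1)$ and put $\gamma=1/\beta$. Choose exponents with
$$
\tfrac12<s_0<\tfrac1{1+\beta},\qquad 1-s_0<s_1<s_2<\tfrac12,
$$
and then $\epsilon>0$ much smaller than $\gamma-1$ and $1/2-s_2$.

Let $\varpi$ be a Schwartz function with $\|\varpi\|_2=1$ and Fourier transform supported in $[-1/2,1/2]$. We use independent random variables $\omega$ of density $|\varpi|^2$. They have all moments, and
\begin{equation}\label{e.char}
\E\, e^{it\omega}=0\quad\text{for }|t|\ge1.
\end{equation}
Let $\zeta$ be smooth, even and supported in $[-2,2]$, with $\zeta'<0$ on $(0,2)$. Given $b>0$, put
$$
F_j(Y)=b\sum_\ell\sum_k\ell^{1+\beta}\,\omega_{j,\ell,k}\,\zeta(|Y|/\ell-k).
$$
Here the \emph{scale} $\ell$ runs over the negative powers of $2$, and $k$ runs over the integers for which the term is supported in $\bar I$. We will use the following fact several times:
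\begin{itemize}
\item[$(*)$] if $Y\in I$ is at distance at least $4\ell$ from $\partial I$, then for some term of scale $\ell$ both $\zeta$ and $|\zeta'|$ are bounded below at $|Y|/\ell-k$.
\end{itemize}
By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{e.size}
|\omega_{j,\ell,k}|\le C_\kappa\ell^{-\kappa}\quad\text{for every }\kappa>0.
\end{equation}
In particular $F_j\in C^{1,\beta'}$ for every $\beta'<\beta$.

On the event that all $|V_j|\le1/2$, let $g$ be obtained from $g_1$ by placing in each $D_j$ the lens with phase $F_j$. Letting $b\to0$, we see that theorem~\ref{t.main} is a consequence of:

\begin{thm}\label{t.reduced}
Almost surely on this event, $g$ is QUE.
\end{thm}

From now on $c$ denotes small positive deterministic exponents. Constants $C$, and those implied by $O$ and $\lesssim$, may depend on the realization of the $F_j$, but not on the frequencies or on the eigenfunction.

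The next lemma expresses the roughness of the twists.

\begin{lemma}\label{l.rough}
Almost surely the following holds. Let $K\ge1$ be a power of $2$, and let $J\subset I$ be an interval with $|J|\ge K^{-\gamma(1-\epsilon)}$. If $|f|\le1$ and $f$ has spectrum in $\{K\le|\xi|\le4K\}$, then
$$
\left|\frac1{|J|}\int_Jf(G_j(Y))\,dY\right|\le CK^{-c}.
$$
\end{lemma}

\begin{proof}
Let $N=K^{\epsilon/2}$. Up to an admissible error, we may assume that $J$ belongs to a fixed partition of $I$ into intervals of length comparable to $(N/K)^\gamma$. Take $\kappa>0$ with $\gamma(1-\kappa)>1+5\kappa$, and a scale $\ell$ comparable to $(N^\kappa/K)^\gamma$. Then $K\ell^\beta\to\infty$.

Fix $f$ and condition on the other scales. By $(*)$ and \eqref{e.char}, $f(G_j(Y))$ has mean zero unless $Y$ is within $4\ell$ of $\partial I$. Cut $J$ into intervals of length $\ell$. There are at least $N^{1+5\kappa}$ of them, and the integrals over them split into boundedly many families of independent variables. By Hoeffding's inequality, the average over $J$ is $O(N^{-\kappa})$ outside an event of probability $O(\exp(-N^{1+3\kappa}))$.

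By \eqref{e.size}, for large $K$ the set $G_j(J)$ lies in one of $K^2$ fixed intervals of length $N^{1+\kappa}/K$. The functions $f$ are $4K$-Lipschitz, so on such an interval they admit an $N^{-\kappa}$-net of cardinality $\exp(O(N^{1+2\kappa}))$. A union bound and the Borel--Cantelli lemma finish the proof.
\end{proof}

\subsection{Incoming and outgoing waves}

Let $h$ run over the sequence $n^{-1/10}$. Every large $\lambda$ satisfies $|\lambda-1/h|\le h^9$ for some such $h$, and $\psi$ will denote any normalized eigenfunction of $g$ with such a frequency $\lambda$. Replacing $\lambda$ by $1/h$ in the formulas below produces errors $O(h^2)$, which we absorb without comment. We say that an event is \emph{overwhelming} if its complement has probability $O(h^N)$ for all $N$.

Let $H_m^\pm(\rho)$ be the Hankel functions $H_m^{(1)}(\rho/h)$ and $H_m^{(2)}(\rho/h)$, multiplied by $h^{-1/2}$ and by a constant that gives them unit flux. For $|hm|\le3$ they have size of order one on $4\le\rho\le6$. In the flat annulus $2\le\rho\le6$ of $D_j$, the $m$-th angular Fourier coefficient of $\psi$ is
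$$
v^+_{j,m}H_m^+ + v^-_{j,m}H_m^- .
$$
We keep the indices $|hm|\le3$ and obtain vectors $v_j^\pm\in\ell^2(\Z)=L^2(\T)$ of norm $O(1)$. On this space $Y$ denotes multiplication by $hm$.

\begin{lemma}\label{l.wkb}
We have $v_j^+=S_jv_j^-+O(h^c)$, where $S_j=\exp(iF_j(Y)/h)$.
\end{lemma}

\begin{proof}
The $m$-th coefficient is a multiple of the real solution of
$$
h^2w''+p^2w=0,\qquad p^2=\rho(x)^2-Y^2,
$$
that is bounded as $x\to-\infty$. Where $p^2>0$, write $w=A\sin\vartheta$ and $hw'=Ap\cos\vartheta$. Then
$$
\vartheta'=\frac ph+\frac{p'}{2p}\sin2\vartheta .
$$
Let $\rho(x_0)=|Y|$. We claim that on $4\le\rho\le6$,
\begin{equation}\label{e.phase}
\vartheta(x)=\frac\pi4+\frac1h\int_{x_0}^xp\,dx+O(h^c)\pmod\pi .
\end{equation}
This also applies to $V=0$, and by \eqref{e.abel} the two integrals differ by $F_j(Y)/2$. So the claim implies the lemma.

We first prove \eqref{e.phase} at one point $x_1$. Suppose that $|Y|\ge h^{1/2}$. Put $\tilde h=h/|Y|$, $d=\tilde h^{2/3-\kappa}$ with $\kappa$ small, and $x_1=x_0+d$. For $|x-x_0|\le d$ we have
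$$
p^2/Y^2=k(x-x_0)+O(d^{1+\alpha'}),
$$
with $k$ of order one. By Sturm's comparison theorem, the phase lies between those of two Airy equations whose turning points differ by $O(d^{1+\alpha'})$. At $x_0-d$ the numbers $w$ and $w'$ have the same sign. Hence the comparison solutions are the recessive Airy functions, up to exponentially small errors. Their asymptotics give \eqref{e.phase} at $x_1$, with error $O(\tilde hd^{-3/2}+d^{3/2+\alpha'}/\tilde h)=O(h^c)$.

If $|Y|<h^{1/2}$, take $\rho(x_1)=h^{2/5}$. Since $V=O(\rho^2)$, for $x\le x_1$ we have $\rho=\mathrm{const}\cdot e^x(1+O(h^{4/5}))$. Comparison with two Bessel equations, together with the Debye asymptotics \cite{O}, again gives \eqref{e.phase} at $x_1$.

In both cases $h\rho^2/p^3=O(h^c)$ for $x\ge x_1$. Since $\rho'$ is H\"older, the functions $\vartheta'$ and $p'/p$ vary by a factor $1+O(h^c)$ while $\vartheta$ increases by $\pi$. So the oscillating term in $\vartheta'$ contributes $O(h^c)\bigl(1+\int p'/p\bigr)=O(h^c|\log h|)$.
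\end{proof}

\subsection{Propagation}

On $L^2(\T)$ we use the anti-Wick quantization, denoted $\Op$. It is positive, it is covariant under rotations, and $\|\Op(a)\|\le\sup|a|$. Its entry $(m,m')$ is a multiple of a Gaussian average, of width $\sqrt h$ around $Y=h(m+m')/2$, of the $(m-m')$-th Fourier coefficient of $a$. Thus
$$
\nu_j^\pm(a)=\langle\Op(a)v_j^\pm,v_j^\pm\rangle
$$
defines positive measures of bounded mass on $\T\times\R$. With a suitable origin for $\phi$, they describe the chords along which $\psi$ enters and leaves $D_j$.

Between two consecutive discs of an itinerary we have $g=g_1$, which is smooth. So the standard propagation theory \cite[chapters 10--12]{Zw} applies. It gives microlocally unitary Fourier integral operators $R_q$, which depend only on $g_1$ and $h$ and quantize the changes of coordinates, such that
\begin{equation}\label{e.fio}
v^-_{j_{q-1}}=R_qv^+_{j_q}+O(h^c)\quad\text{microlocally on }\cN .
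\end{equation}

\begin{lemma}\label{l.egorov}
Fix $s<1/2$ and let $|a|\le1$.
\begin{enumerate}
\item If $a$ is supported in a fixed compact subset of $\cN$ and $\Lip\,a\le h^{-s}$, then $\nu^-_{j_{q-1}}(a)=\nu^+_{j_q}(a)+O(h^c)$, each side being read in its own coordinates.
\item If $a$ depends only on $Y$, or is supported at distance at least $h^s$ from $\T\times I$, then $\nu_j^+(a)=\nu_j^-(a)+O(h^c)$.
\item If the frequencies of $a$ in $\phi$ are at most $4K$, where $K\le h^{-\beta s}$, then $\nu_j^+(a)=\nu_j^-(a\circ\tau_j)+O(h^c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $s<s'<1/2$. For (1), mollify $a$ at scale $h^{s'}$, then use \eqref{e.fio} and Egorov's theorem in the class $S_{s'}$. Part (2) follows from lemma~\ref{l.wkb}, because $S_j$ is diagonal and equals $1$ outside $I$.

In (3), the matrices $S_j^*\Op(a)S_j$ and $\Op(a\circ\tau_j)$ have bandwidth $4K$. So it suffices to compare their diagonal blocks of size $12K$. Consider a block located at $Y_0$. There $F_j/h$ differs from its linearization at $Y_0$ by $O(K(hK)^{\beta'})$. Also, $a\circ\tau_j$ differs from $\tilde a(\phi,Y)=a(\phi+G_j(Y_0),Y)$ by $O(Kh^{\beta's'})$ when $|Y-Y_0|\le h^{s'}$. If $\beta'$ is close to $\beta$, both blocks are therefore within $O(h^c)$ of the block of $\Op(\tilde a)$.
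\end{proof}

\section{Plan of proof}

A lens converts an oscillation in $\phi$ into a much faster oscillation in $Y$. By \eqref{e.transv}, the preceding lens sees this as an oscillation in its own variable $\phi$. Following a test function backwards, we reach frequencies close to $h^{-1/2}$ after $O(\log|\log h|)$ lenses. At those frequencies we can use the randomness of the phases.

All test functions are real. Let $c_1>0$ be small compared with $\epsilon$ and with the exponent in lemma~\ref{l.rough}.

\begin{defn}
The class $\cI_K$ of \emph{incoming tests} consists of the functions $a$ supported in $\{|Y|\le5/2\}$ such that
$$
|a|\le1,\qquad \Lip\,a\le K^{1+\epsilon},\qquad|\partial_\phi a|\le K^{1-3\epsilon},
$$
and whose average over any segment $\{\phi\}\times J$ with $|J|=K^{-1+\epsilon}$ has modulus at most $K^{-c_1}$.
\end{defn}

\begin{defn}
For $K$ a power of $2$, the class $\cO_K$ of \emph{outgoing tests} consists of the functions $a$ with $|a|\le1$ and $\Lip\,a\le K^{1+5\epsilon}$, whose frequencies in $\phi$ have modulus in $[K,4K]$, and which vanish where $Y$ is within $K^{-1-5\epsilon}$ of $\R\smallsetminus I$.
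\end{defn}

For $\delta>0$, let $\theta^{\rm in}_\delta(Y)$ be the piecewise linear function that vanishes within $\delta$ of $\R\smallsetminus I$ and equals $1$ at distance at least $2\delta$ from that set. Define $\theta^{\rm out}_\delta$ in the same way, with $I$ in place of $\R\smallsetminus I$. The \emph{edge test} $e_\delta=1-\theta^{\rm in}_\delta-\theta^{\rm out}_\delta$ belongs to $C\cI_{1/\delta}$.

The proof rests on three propositions. In the first two we fix a realization that satisfies \eqref{e.size} and lemma~\ref{l.rough}.

\begin{prop}\label{p.criterion}
Suppose that all high energy limits of the measures $\nu_j^\pm$ satisfy
\begin{equation}\label{e.goal}
|\nu_j^-(a)|\le CK^{-c}\ \text{ for }a\in\cI_K,\qquad
|\nu_j^+(a)|\le CK^{-c}\ \text{ for }a\in\cO_K,
\end{equation}
whenever $K$ is a power of $2$. Then $g$ is QUE.
\end{prop}

The next proposition exchanges a test for tests of higher frequency, in two moves.

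\begin{prop}\label{p.cascade}
Let $K$ be large.
\begin{enumerate}
\item Let $a\in\cI_K$ with $K\le h^{-s_2}$, and put $\delta=K^{-1-2\epsilon}$. Then
$$
|\nu_i^-(a)|\le\sum_n|\nu^+_{i_n}(a_n)|+C\sum_j\nu_j^-(e_\delta)+CK^{-c}.
$$
Here there are $O(\log K)$ tests $a_n\in C\cO_{K_n}$, with $K^{1-2\epsilon}\le K_n\le K^{1+3\epsilon}$. They are obtained from $a$ by deterministic linear operations.
\item Let $a\in\cO_K$ with $K^\gamma\le h^{-s_2}$. Let $\tilde G_j$ be the sum of the terms of $G_j$ of scale at least $K^{-\gamma(1+\epsilon/2)}$, and put $a'(\phi,Y)=a(\phi+\tilde G_j(Y),Y)$. Then $a'\in C\cI_{K^\gamma}$ and
$$
|\nu_j^+(a)-\nu_j^-(a')|\le CK^{-c}.
$$
\end{enumerate}
\end{prop}

\begin{prop}\label{p.end}
Each of the following bounds holds on an overwhelming event, simultaneously for all $\psi$.
\begin{enumerate}
\item $\nu_j^-(e_\delta)\lesssim h^c$ for all $\delta\le h^{s_2}$.
\item $|\nu_j^+(a)|\lesssim h^c\sup|a|$. Here $h^{-\beta s_2}\le K\le h^{-s_2(1+3\epsilon)}$, and $a$ is a given random multiple of an element of $\cO_K$ that depends only on the variables of scale at least $K^{-1-5\epsilon}$.
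\end{enumerate}
The probability estimates are uniform in $a$ and $K$.
\end{prop}

\begin{proof}[Proof of theorem~\ref{t.reduced}]
Start from a deterministic test and apply the two parts of proposition~\ref{p.cascade} for as long as their hypotheses hold. This produces a tree of tests. From one incoming test to the next, $K$ increases at least to $K^{1+2\epsilon}$. So the tree has depth $O(\log|\log h|)$ and $h^{-o(1)}$ vertices.

By induction, an incoming test of level $K$ in the tree depends only on the scales $\ge K^{-1-\epsilon}$, and an outgoing one only on the scales $\ge K^{-1-5\epsilon}$. Hence proposition~\ref{p.end} applies to the leaves. By the Borel--Cantelli lemma, almost surely its bounds hold for all the leaves once $h$ is small.

All levels are at most $1/h$, so $h^c\le K^{-c}$. Let $K_0$ be such that
$$
C(\log K)\left(K^{-c}+K^{-(1+2\epsilon)c/2}\right)\le K^{-c/2}\quad\text{for }K\ge K_0.
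$$
Going back from the leaves, we find that each test $a\in A\cI_K$ of the tree with $K\ge K_0$ satisfies $|\nu_j^-(a)|\le AK^{-c/2}$. Part (2) of proposition~\ref{p.cascade} gives the corresponding bound for outgoing tests. Notice that $K_0$ does not depend on the initial test or on $h$.

Apply this to a countable uniformly dense subset of each $\cI_K$ and $\cO_K$. We obtain \eqref{e.goal}, and proposition~\ref{p.criterion} concludes the proof.
\end{proof}

The first two propositions are proved below. The third takes up the next section.

\begin{proof}[Proof of proposition~\ref{p.criterion}]
Take a sequence of eigenfunctions along which the semiclassical measure $\mu$ and the limits $\nu_j^\pm$ exist. Complex conjugation of $\psi$ exchanges $\nu_j^+$ and $\nu_j^-$, up to reversing the chords. So both signs satisfy both bounds in \eqref{e.goal}.

\smallskip
\emph{Regularity.}
The edge tests show that the $\delta$-neighborhood of $\T\times\partial I$ has mass $O(\delta^c)$. Let $a$ be a bounded function whose frequencies in $(\phi,Y)$ have size comparable to $K$. Split it smoothly according to the frequency in $\phi$, and multiply by $\theta^{\rm in}_{1/K}$. The part with frequencies below $K^{1-3\epsilon}$ lies in $C\cI_K$. The rest is a sum of $O(\log K)$ elements of classes $C\cO_{K'}$ with $K'\gtrsim K^{1-3\epsilon}$.

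Therefore the Littlewood--Paley pieces of $\nu_j^\pm|_{\T\times I}$ have $L^1$ norm $O(K^{-c})$. So these measures have densities $f_j^\pm$, and
$$
\Omega(t):=\sum_{j,\pm}t^{-2}\iint_{z,z'\in\T\times I,\ |z-z'|\le t}|f_j^\pm(z)-f_j^\pm(z')|\,dz\,dz'\lesssim t^c .
$$
By lemma~\ref{l.egorov}, $f_j^+\circ\tau_j=f_j^-$. Hence the quantity
$$
\Phi(t)=\sum_j\sup_{|r|\le t}\|f_j^\pm(\cdot+r,\cdot)-f_j^\pm\|_{L^1}
$$
does not depend on the sign. We claim that for small $t$,
\begin{equation}\label{e.two}
\Omega(t)\lesssim\Phi(t)\lesssim\Omega(t^{\gamma(1-2\epsilon)}).
\end{equation}

\smallskip
\emph{The first inequality.}
Follow a chord of $D_i$ backwards to the first disc $D_l$ that is crossed with $Y\in\bar I$. By lemma~\ref{l.egorov}, this map identifies $f_i^-$ with $f_l^+$ away from the curves $\{Y_q\in\partial I\}$, $q\ge1$. There are finitely many such curves, and by \eqref{e.transv} they are transverse to the circles $\{Y=\mathrm{const}\}$.

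So, given $C_1$, any square of side $t$ in $\T\times I$ can be translated by $O(t)$ in $\phi$ to a square at distance at least $C_1t$ from these curves. Near the new square, use as coordinates the values of $Y$ in $D_i$ and in $D_l$. Two of its points are then joined by a rotation in $D_i$ followed by a rotation in $D_l$, both of angle $O(t)$. The changes of variables have bounded Jacobians. Integrating and summing over a cover by squares, we bound the contribution of $f_i^-$ to $\Omega(t)$ by $C\Phi(Ct)\lesssim\Phi(t)$. For $f_i^+$, follow the chords forwards.

\smallskip
\emph{The second inequality.}
Let $J\subset I$ have length comparable to $t^{\gamma(1-2\epsilon)}$, and let $\pi_J$ be the image under $G_j$ of the uniform probability on $J$. By lemma~\ref{l.rough}, the part of $\pi_J$ with frequencies above $K_1=Ct^{-(1-2\epsilon)/(1-\epsilon)}$ has total variation $O(K_1^{-c})$. A translation by $|r|\le t$ changes the remaining part by $O(tK_1)$, which is also small. So $\pi_J$ and its translate share at least half of their mass. In other words, there is a measure of mass $1/2$ on the pairs $(Y',Y'')\in J^2$ with $G_j(Y')-G_j(Y'')=r$, whose marginals are bounded by the uniform probability.

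With norms in $L^1(\T)$, put
$$
d_Y(r)=\|f_j^-(\cdot+r,Y)-f_j^-(\cdot,Y)\|,\qquad
N(Y,Y')=\sum_\pm\|f_j^\pm(\cdot,Y)-f_j^\pm(\cdot,Y')\|.
$$
The function $d_Y$ is even and subadditive, and $f_j^+\circ\tau_j=f_j^-$ gives $d_Y(G_j(Y)-G_j(Y'))\le N(Y,Y')$. Thus $d_Y(r)\le N(Y,Y')+N(Y,Y'')$ for our pairs, and so
$$
d_Y(r)\le\frac4{|J|}\int_JN(Y,Y')\,dY'.
$$
Integrate over $Y\in J$ and sum over a partition of $I$. This proves \eqref{e.two}.

\smallskip
\emph{Identification of $\mu$.}
Since $\gamma(1-2\epsilon)>1$ and $\Omega(t)\lesssim t^c$, iterating \eqref{e.two} gives $\Omega(t)=0$ for small $t$. So the $f_j^\pm$ are locally constant, and $\nu_j^+=\nu_j^-$ on $\{|Y|<3\}$.

Outside the lenses, $\mu$ is invariant under the geodesic flow of $g_1$. Up to a common factor, the $\nu_j^\pm$ are its fluxes along the chords. As they agree, continuing $\mu$ along straight chords yields an invariant measure for $g_1$. Near a chord with $Y\in I$, this measure is a constant multiple of the Liouville measure. By lemma~\ref{l.discs} the same holds near every point, and by connectedness the constant is global.

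Finally, we look inside a lens. Since $g$ is $C^1$, the measure $\mu$ is a probability on $S_g^*M$ that solves the Liouville equation weakly, that is, it annihilates the derivatives of $C^1$ functions along the geodesic field (see \cite{BDL}). Let $\sigma$ be the momentum dual to $x$; it extends smoothly by $0$ over the center. Where $\sigma\ne0$, the orbits are graphs over $x$ that reach the flat annulus and are $C^1$ in $(x,\phi,Y)$. So there $\mu$ is determined by its restriction to the annulus, and it is the same multiple of $L$. What remains is a positive weak solution carried by $\{\sigma=0\}$. It vanishes, because the derivative of $\sigma$ along the geodesic field is $1/(1+V)>0$. Hence $\mu=L$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p.cascade}]
\emph{Part (1):}
Multiply $a$ by an element $\chi$ of the partition of unity, and follow the corresponding itinerary using lemma~\ref{l.egorov}. At each disc, split the test by means of $1=\theta^{\rm in}_\delta+e_\delta+\theta^{\rm out}_\delta$. We keep the first part. The second contributes at most $\nu_j^-(e_\delta)+O(h^c)$, by positivity. The third crosses the lens unchanged, and it vanishes at the last disc. We are left with the terms $\nu^+_{j_q}(a_q)$, where
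$$
a_q=a\,\chi\,\theta^{\rm in}_\delta(Y_q)\prod_{0<q'<q}\theta^{\rm out}_\delta(Y_{q'}),\qquad
\Lip\,a_q\lesssim K^{1+2\epsilon}.
$$

Decompose $a_q$ dyadically in the frequency dual to $\phi_q$. The frequencies above $K^{1+3\epsilon}$ contribute $O(K^{-\epsilon})$ in the uniform norm. Those between $K^{1-2\epsilon}$ and $K^{1+3\epsilon}$ give the required outgoing tests.

The low frequency part is the average of $a_q$ along a level curve of $Y_q$ against a Schwartz kernel of width $K^{-1+2\epsilon}$. Truncate the kernel at length $K^{-1+5\epsilon/2}$. By \eqref{e.transv} we can parametrize the curve by $Y_0$, the coordinate in $D_i$. Freezing the variable $\phi_0$ in $a$ costs $O(K^{-\epsilon/2})$. What is left is the integral of $a(\phi_0,\cdot)$ against a weight with $L^1$ norm $O(1)$ and total variation $O(K^{1-2\epsilon})$; here we use \eqref{e.transv} again, to see that the cutoffs have bounded variation along the curve. Cutting into segments of length $K^{-1+\epsilon}$, we bound this integral by $O(K^{-c_1}+K^{-\epsilon})$.

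\smallskip
\emph{Part (2):}
By \eqref{e.size},
$$
|G_j-\tilde G_j|\lesssim K^{-1-\epsilon/4},\qquad \Lip\,\tilde G_j\lesssim K^{(\gamma-1)(1+\epsilon)}.
$$
Since $|\partial_\phi a|\le4K$, the first bound and lemma~\ref{l.egorov} give the inequality. The second bound gives $\Lip\,a'\lesssim K^{\gamma(1+\epsilon)}$, and clearly $|\partial_\phi a'|\lesssim K^{\gamma(1-3\epsilon)}$.

Let $|J|=K^{-\gamma(1-\epsilon)}$. If $\{\phi\}\times J$ meets the support of $a'$, then $J\subset I$. Pick $Y_*\in J$. On this segment, $a'$ differs from $a(\phi+G_j(Y),Y_*)$ by $O(K^{-\epsilon/4})$. So lemma~\ref{l.rough} gives the required bound on its average.
\end{proof}

\section{Proof of proposition~\ref{p.end}}

Fix the index $j$. Let $\cH$ be the direct sum over all discs of the spaces $\ell^2(\{m;\ hm\in I\})$; its dimension is $O(1/h)$. The restrictions of the vectors $v_l^\pm$ form vectors $\bv^\pm\in\cH$, and the $S_l$ form a unitary operator $S$ on $\cH$.

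\subsection{Step 1. A fixed point equation}

\begin{lemma}\label{l.contraction}
There is a deterministic operator $P$ on $\cH$ such that $\|P\|\le1$ and $\bv^-=P\bv^++O(h^c)$.
\end{lemma}

\begin{proof}
Let $A=-h^2\Delta_{g_1}-1$. Let $\chi(\rho)$ vanish for $\rho\le4$ and equal $1$ for $\rho\ge5$. We modify $\psi$ in each disc. For $|hm|\le3$, replace its $m$-th coefficient by
$$
v_m^-(H_m^++H_m^-)+\chi\,(v_m^+-v_m^-)H_m^+ ,
$$
which is regular at the center. For $|hm|>3$ the region $\rho\le5/2$ is classically forbidden, and we cut the coefficient off between $\rho=2$ and $\rho=5/2$, with exponentially small error. We get a function $w$ with $\|w\|=O(1)$.

Put $\bd=\bv^+-\bv^-$. Let $\cE:\cH\to L^2(M)$ send each basis vector to the function $h^{-1}A(\chi H_m^+e^{im\phi})$ of the corresponding disc. This function is supported in $4\le\rho\le5$, and $\|\cE\|=O(1)$. Since $S_l=1$ outside $I$, lemma~\ref{l.wkb} gives
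$$
Aw=h\cE\bd+O(\eta),\qquad \eta=h^{1+c}.
$$
Green's formula on $\{\rho\le5\}$ gives
$$
\cE^*w=\tfrac i2(\bv^++\bv^-)+D\bd
$$
for a deterministic real diagonal matrix $D$. (This identity fixes the meaning of unit flux.)

Let $\Gamma=(A-i\eta)^{-1}$ and $Z=-i(h\cE^*\Gamma\cE-D)$. Then
$$
\tfrac12(\bv^++\bv^-)=Z\bd+\cE^*\Gamma r,\quad \|r\|=O(\eta),\qquad
\operatorname{Re}Z=h\eta\,\cE^*\Gamma\Gamma^*\cE\ge0 .
$$
The inequality shows that $P=(2Z+1)^{-1}(2Z-1)$ is a contraction, and that $\|(2Z+1)^{-1}\cE^*\Gamma\|\le(h\eta)^{-1/2}$. Solving for $\bv^-$, we get $\bv^-=P\bv^++O(\sqrt{\eta/h})$.
\end{proof}

Thus the contraction $W=SP$ satisfies
\begin{equation}\label{e.fixed}
W\bv^+=\bv^++O(h^c).
\end{equation}

\subsection{Step 2. Cells spread out}

Let $\ell_0$ be a scale comparable to $h^{s_0}$. A \emph{cell} is a set $\{Y\in I;\ k\ell_0\le|Y|<(k+1)\ell_0\}$. The letters $\Pi,\Pi'$ denote projections onto cells.

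\begin{lemma}\label{l.spread}
There are boundedly many deterministic operators $B_n:\cH\to\ell^2(\Z)$ and $Q_n:\ell^2(\Z)\to\ell^2(\Z)$, of norm $O(1)$, such that:
\begin{enumerate}
\item $1_{\{|Y|\le9/4\}}v_j^-=\sum_nQ_nB_n\bv^++O(h^c)$;
\item each $B_n$ either is the restriction to a disc other than $D_j$, or has its range in two cells;
\item $\|1_J(Y)Q_n\Pi\|\lesssim h^{c}$ for every cell and every interval $J$ of length $O(h^{s_1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta(Y)$ be smooth at scale $\ell_0$ and equal to $1$ outside $I$. We take it to vanish on $I$, except in the two cells that touch $\partial I$. By lemmas~\ref{l.wkb} and~\ref{l.contraction}, in each disc
$$
v_l^+=\theta(Y)v_l^-+(\bv^+)_l-\theta(Y)(P\bv^+)_l+O(h^c).
$$
Localize $v_j^-$ with the partition of unity. Then use \eqref{e.fio} and this identity alternately along the itinerary, expanding only the term $\theta(Y)v_l^-$. This is legitimate because $\theta(Y)$ is a convolution in $\phi$ at scale $h/\ell_0$, and so it respects fixed microlocal cutoffs. At the last disc $\theta$ vanishes microlocally. No itinerary returns to $D_j$, so we obtain (1) and (2). Up to fixed cutoffs, each $Q_n$ has the form
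$$
R_1\,\theta(Y)\,R_2\cdots\theta(Y)\,R_q .
$$

Write $\theta=\theta_1+\theta_2$, where $\theta_1$ is smooth at scale $h^{s_1}$ and $\theta_2$ is supported within $h^{s_1}$ of $\partial I$. Suppose first that only $\theta_1$ occurs in the product. Since $s_1<1/2$, the product is then a Fourier integral operator with amplitude in $S_{s_1}$. By \eqref{e.transv}, it sends each Fourier mode to a Lagrangian state that is transverse to the level curves of $Y$. So its matrix entries are $O(h^{1/2})$. Using the Hilbert--Schmidt norm, we bound the block in (3) by
$$
C\left(h\cdot h^{s_1-1}\cdot h^{s_0-1}\right)^{1/2}=Ch^{(s_0+s_1-1)/2}.
$$
If $\theta_2$ occurs, apply the same estimate to the part of the product that begins with its rightmost occurrence.
\end{proof}

\subsection{Step 3. Flat observables}

Let $T$ be a self-adjoint matrix on the indices $|hm|\le9/4$, with $\|T\|\le1$. We call it \emph{flat} if
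$$
\|\Pi Q_n^*TQ_{n'}\Pi'\|\le h^c\quad\text{for all }n,n',\Pi,\Pi' .
$$

For part (1) of the proposition, let $T$ be the projection onto the $h^{s_1}$-neighborhood of $\partial I$. It is flat by lemma~\ref{l.spread}, and $\nu_j^-(e_\delta)\le\langle Tv_j^-,v_j^-\rangle+O(h)$.

For part (2), assume that $\sup|a|=1$. Take a scale $\ell_1$ comparable to $\min(h^{s_1},K^{-1-6\epsilon})$. In the given range of $K$ we have
\begin{equation}\label{e.scales}
K\ell_1^\beta\to\infty,\qquad hK/\ell_1\to0 ,
\end{equation}
and $a$ does not depend on the variables of scale $\ell_1$ or $\ell_0$. Let $T_0$ be the compression of $\Op(a)$ to the points of $I$ at distance at least $4\ell_1$ from $\partial I$. In view of the support of $a$, it differs from $\Op(a)$ by $O(h)$. Put $T=S_j^*T_0S_j$, so that
$$
\nu_j^+(a)=\langle Tv_j^-,v_j^-\rangle+O(h^c).
$$

\begin{lemma}
This $T$ is flat on an overwhelming event.
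\end{lemma}

\begin{proof}
Condition on all scales except $\ell_1$. The entry $(m,m')$ of $T$ vanishes unless $K\le|m-m'|\le4K$, and it carries the factor $\exp(i(F_j(hm')-F_j(hm))/h)$. By $(*)$ and \eqref{e.scales}, some variable of scale $\ell_1$ appears in this phase with a coefficient of modulus greater than $1$. So $\E T=0$, by \eqref{e.char}.

Cut $I$ into intervals $J$ of length $\ell_1$, and let $J^*$ be the concentric interval of triple length. The matrix to be estimated is the sum of
$$
X_J=\Pi Q_n^*\,1_J\,T\,1_{J^*}\,Q_{n'}\Pi' .
$$
These are centered, and they split into boundedly many independent families. By lemma~\ref{l.spread}, $\|X_J\|\le Ch^{2c}$ and
$$
\sum_JX_JX_J^*\le Ch^{2c}\sum_J\Pi Q_n^*1_JQ_n\Pi\le Ch^{2c},
$$
with deterministic constants. The same bound holds for $\sum_JX_J^*X_J$.

We now use the matrix Bernstein inequality \cite[theorem~1.6]{T}. For independent centered $d\times d'$ matrices of norm at most $r$, with $\|\sum\E XX^*\|$ and $\|\sum\E X^*X\|$ at most $\varsigma^2$, it bounds the probability that $\|\sum X\|\ge t$ by $(d+d')\exp(-t^2/(2\varsigma^2+2rt/3))$. Taking $t=h^{c/2}$ proves the lemma.
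\end{proof}

\subsection{Step 4. Averaging over the finest phases}

Call \emph{free} the variables of scale $\ell_0$ that belong to discs other than $D_j$. The matrix $T$ does not depend on them. We fix all the other variables, in such a way that $T$ is flat. Put
$$
B=\sum_nQ_nB_n,\qquad \bT=B^*TB .
$$
It remains to prove that $\langle\bT\bv^+,\bv^+\rangle=O(h^c)$.

Say that $w\in\cH$ \emph{occupies $k$ cells} if its components in the discs other than $D_j$ are supported in at most $k$ cells. In that case each $B_nw$ is supported in at most $k+2$ cells. So flatness and the Cauchy--Schwarz inequality give
\begin{equation}\label{e.sparse}
|\langle\bT w,w\rangle|\le C(k+2)h^c\|w\|^2 .
\end{equation}

Let $N$ be the integer part of $h^{-c_2}$, where $c_2>0$ is small compared with the previous exponents.

\begin{lemma}\label{l.moment}
If $z\in\mathbb{C}$ and $|z|\le2N^{-1/2}$, then $\E\|(We^{z\bT})^N\|^2\le C/h$, with $C$ deterministic.
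\end{lemma}

\begin{proof}
Fix a basis vector $e$ of $\cH$. Consider the function of the free variables
$$
(We^{z\bT})^te\cdot\prod\varpi(\omega),
$$
and let $\Psi_t(\xi)\in\cH$ be its unitary Fourier transform. By Plancherel's theorem, $\E\|(We^{z\bT})^te\|^2=\|\Psi_t\|^2$.

The operators $P$ and $e^{z\bT}$ act pointwise in $\xi$. Up to fixed phases, $S$ translates the component of index $(l,m)$, for $l\ne j$, by the vector whose $(l,k)$-coordinates are
$$
b\,h^{-1}\ell_0^{1+\beta}\,\zeta(|hm|/\ell_0-k).
$$
These coordinates are \emph{nonnegative}, and at most four of them are nonzero. At time $0$ all coordinates of $\xi$ lie in $[-1/2,1/2]$. So on the support of $\Psi_t$ all coordinates are at least $-1/2$, and at most $4t$ of them exceed $1/2$.

On the other hand, $h^{-1}\ell_0^{1+\beta}\to\infty$. Suppose that $t\ge1$ and that the component $(l,m)$ of $\Psi_t(\xi)$ is nonzero, with $l\ne j$ and $hm$ not within $4\ell_0$ of $\partial I$. By $(*)$, the last translation has pushed above $1/2$ a coordinate whose bump contains $hm$. Each bump meets boundedly many cells. Therefore, \emph{for each $\xi$, the vector $\Psi_t(\xi)$ occupies $O(t+1)$ cells.}

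Applying \eqref{e.sparse} for each $\xi$, we get for $t<N$
$$
\|\Psi_{t+1}\|^2\le\|e^{z\bT}\Psi_t\|^2
\le\left(1+CNh^c|z|+C|z|^2\right)\|\Psi_t\|^2\le(1+C/N)\|\Psi_t\|^2 .
$$
Hence $\|\Psi_N\|\le C$. Now sum over the basis.
\end{proof}

\subsection{Step 5. Back to the eigenfunctions}

By lemma~\ref{l.moment}, Cauchy's formula and Markov's inequality, on an overwhelming event
\begin{equation}\label{e.growth}
\log\|(We^{z\bT})^N\|\le\log^2h\quad\text{for all }|z|\le N^{-1/2}.
\end{equation}
This event does not involve $\psi$. To exploit it we use complex interpolation, in the spirit of \cite{SBT}.

If $\|\bv^+\|\le h^{c/2}$, with $c$ as in \eqref{e.fixed}, there is nothing to prove. Otherwise let $w=\bv^+/\|\bv^+\|$. Since $W$ is a contraction, $\|W^*w-w\|^2\le2\|Ww-w\|$. So \eqref{e.fixed} and the choice of $c_2$ give
$$
\|Ww-w\|+\|W^*w-w\|\lesssim N^{-4}.
$$
The entire function $f(z)=\langle(We^{z\bT})^Nw,w\rangle$ then satisfies
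$$
f(0)=1+O(N^{-3}),\qquad f'(0)=N\langle\bT w,w\rangle+O(N^{-2}),
$$
and $|f''|\lesssim N^2$ for $|z|\le1/N$. Consequently
\begin{equation}\label{e.lower}
\log|f(\pm N^{-2})|=\pm N^{-1}\langle\bT w,w\rangle+O(N^{-2}).
\end{equation}

As $\bT$ is self-adjoint, $\log|f|\le0$ on the imaginary axis. Consider either half of the disc $|z|\le N^{-1/2}$. Seen from the point $\pm N^{-2}$, its semicircle has harmonic measure $O(N^{-3/2})$. By subharmonicity and \eqref{e.growth},
$$
\log|f(\pm N^{-2})|\le CN^{-3/2}\log^2h .
$$
Comparing with \eqref{e.lower}, we obtain $|\langle\bT w,w\rangle|\lesssim N^{-1/2}\log^2h$. Since $\|\bv^+\|=O(1)$, both parts of proposition~\ref{p.end} follow. \qed

\begin{thebibliography}{99}

\bibitem{A} N.~Anantharaman. Entropy and the localization of eigenfunctions. \emph{Ann. of Math.} 168 (2008).

\bibitem{BDL} N.~Burq, B.~Dehman, J.~Le~Rousseau. Measure propagation along a $C^0$-vector field and wave controllability on a rough compact manifold. \emph{Anal. PDE} 17 (2024).

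\bibitem{CG} S.~Chatterjee, J.~Galkowski. Arbitrarily small perturbations of Dirichlet Laplacians are quantum unique ergodic. \emph{J. Spectr. Theory} 8 (2018); arXiv:1603.00597.

\bibitem{CdV} Y.~Colin de Verdi\`ere. Ergodicit\'e et fonctions propres du laplacien. \emph{Comm. Math. Phys.} 102 (1985).

\bibitem{D} V.~Donnay. Geodesic flow on the two-sphere. I. Positive measure entropy. \emph{Ergodic Theory Dynam. Systems} 8 (1988).

\bibitem{DP} V.~Donnay, C.~Pugh. Finite horizon Riemann structures and ergodicity. \emph{Ergodic Theory Dynam. Systems} 24 (2004).

\bibitem{DS} E.~Doron, U.~Smilansky. Semiclassical quantization of chaotic billiards: a scattering theory approach. \emph{Nonlinearity} 5 (1992).

\bibitem{DJ} S.~Dyatlov, L.~Jin. Semiclassical measures on hyperbolic surfaces have full support. \emph{Acta Math.} 220 (2018).

\bibitem{GG} L.~Galeati, M.~Gubinelli. Mixing for generic rough shear flows. \emph{SIAM J. Math. Anal.} 55 (2023).

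\bibitem{G} S.~Gomes. KAM Hamiltonians are not quantum ergodic. \emph{Anal. PDE} 16 (2023).

\bibitem{H} A.~Hassell. Ergodic billiards that are not quantum unique ergodic. \emph{Ann. of Math.} 171 (2010).

\bibitem{L} E.~Lindenstrauss. Invariant measures and arithmetic quantum unique ergodicity. \emph{Ann. of Math.} 163 (2006).

\bibitem{N} S.~Nonnenmacher. Quantum ergodicity and semiclassical measures: mathematical results. arXiv:2606.12098.

\bibitem{O} F.~W.~J.~Olver. \emph{Asymptotics and special functions.} Academic Press, 1974.

\bibitem{RS} Z.~Rudnick, P.~Sarnak. The behaviour of eigenstates of arithmetic hyperbolic manifolds. \emph{Comm. Math. Phys.} 161 (1994).

\bibitem{Sh} A.~Shnirelman. Ergodic properties of eigenfunctions. \emph{Uspekhi Mat. Nauk} 29 (1974).

\bibitem{SBT} D.~Sutter, M.~Berta, M.~Tomamichel. Multivariate trace inequalities. \emph{Comm. Math. Phys.} 352 (2017).

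\bibitem{T} J.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12 (2012).

\bibitem{V} J.~VanderKam. $L^\infty$ norms and quantum ergodicity on the sphere. \emph{Internat. Math. Res. Notices} (1997).

\bibitem{Z87} S.~Zelditch. Uniform distribution of eigenfunctions on compact hyperbolic surfaces. \emph{Duke Math. J.} 55 (1987).

\bibitem{Z92} S.~Zelditch. Quantum ergodicity on the sphere. \emph{Comm. Math. Phys.} 146 (1992).

\bibitem{Zw} M.~Zworski. \emph{Semiclassical analysis.} Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
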